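\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\cidim}{CI-dim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pd}{pd}
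\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\title[Quasi-deformations]{Quasi-deformations and complete intersection dimension in local algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a direct sum of two modules of finite complete intersection dimension can have infinite complete intersection dimension, and that a module of finite complete intersection dimension can have infinite virtual projective dimension. This settles two basic questions about the invariant introduced by Avramov, Gasharov and Peeva. The first phenomenon occurs for cyclic modules over artinian Gorenstein algebras over any field, where finiteness of the invariant also fails to be transitive. The proofs rest on an obstruction to deforming a local ring that no flat extension can remove. We use it to show that the directions in which a local ring admits quasi-deformations can be cut out by any prescribed homogeneous equations. We also obtain a standard graded algebra with no embedded deformation whose conormal module has a free summand.
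\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Infinite free resolutions are best understood over complete intersections, and much of that theory depends on only one feature of these rings: they can be deformed so that a given module acquires finite projective dimension. Complete intersection dimension isolates this feature and makes it available over an arbitrary local ring. The purpose of this paper is to decide whether the deformations that serve different modules can be combined, and whether the flat extension allowed in the definition is really needed.

A \emph{quasi-deformation} of a commutative noetherian local ring $R$ is a diagram of local homomorphisms $R\to R'\leftarrow Q$ in which the first map is flat and the second is surjective with kernel generated by a regular sequence. Following Avramov, Gasharov and Peeva \cite{AGP}, a finitely generated $R$-module $M$ has \emph{finite complete intersection dimension}, written $\cidim_RM<\infty$, if $\pd_Q(R'\otimes_RM)$ is finite for some quasi-deformation. The invariant lies between projective dimension and Gorenstein dimension, and it is finite for all modules exactly when $R$ is complete intersection.

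Unlike its two neighbors, it is not defined by the vanishing of a functor. As a result it has remained open whether its finiteness passes from two terms of a short exact sequence to the third, even when the sequence splits; see \cite{AGP,SW} for the foundations of the theory and \cite{DFG} for recent developments. Our first result shows that it does not. Recall that a nonzero element $x$ of the maximal ideal is an \emph{exact zero-divisor} if $(0:x)\cong R/(x)$.

\begin{introthm}\label{intro:sum}
Over every field $k$ there is an artinian Gorenstein local $k$-algebra $R$, with exact zero-divisors $x_1$ and $x_2$, such that:
\begin{enumerate}[\rm(1)]
\item the $R$-modules $R/(x_1)$ and $R/(x_2)$ have finite complete intersection dimension;
\item their direct sum has infinite complete intersection dimension;
\item for $S=R/(x_1)$ and $T=R/(x_1,x_2)$, both $\cidim_RS$ and $\cidim_ST$ are finite, while $\cidim_RT$ is infinite.
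\end{enumerate}
\end{introthm}

This is proved in Section~\ref{sec:sums}. There we show more generally that any simplicial complex can occur as the set of those subfamilies of a family of modules whose direct sum has finite complete intersection dimension.

The resolutions at issue go back to Shamash \cite{Sha} and Eisenbud \cite{Eis}, who turned a finite resolution over $Q$ into a resolution over the quotient by a regular sequence. Briggs, Cameron, Letz and Pollitz \cite{BCLP} have placed this construction within a general theory of universal resolutions along Koszul homomorphisms. Every such construction begins with the choice of a homomorphism from some ring $Q$. Theorem~\ref{intro:sum} says that among complete intersection homomorphisms there need not be a choice that serves two given modules at once, even after a flat extension, although each module is served by one.

Avramov's \emph{virtual projective dimension} \cite{Avr89a} is the predecessor of complete intersection dimension. It is defined in the same way, except that $R'$ must be the completion of $R$, with the residue field enlarged if it is finite. Takahashi's \emph{upper complete intersection dimension} \cite{Tak} allows any flat extension with regular closed fiber. To our knowledge no module has been found that distinguishes virtual projective dimension from complete intersection dimension. In Section~\ref{sec:vpd} we show that singular fibers cannot be avoided.

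\begin{introthm}\label{intro:vpd}
Over every field there is a standard graded algebra whose localization at the irrelevant ideal has a cyclic module of finite complete intersection dimension and infinite upper complete intersection dimension. In particular, this module has infinite virtual projective dimension.
\end{introthm}

\begin{center}
$\ast$
\end{center}

The difficulty in showing that a module has infinite complete intersection dimension is that all flat extensions must be excluded. The usual method is to violate a homological consequence of finiteness, such as finite Gorenstein dimension, or finite generation of $\Ext_R(M,k)$ over central classes of degree two \cite{AGP,AS}. Avramov, Henriques and \c{S}ega \cite[Theorem~3.5]{AHS} used the latter to find an exact zero-divisor $x$ with $\cidim_RR/(x)=\infty$. These conditions are preserved by direct sums, so they cannot lead to Theorem~\ref{intro:sum}.

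Central classes of degree two record only the first order behavior of a deformation, and we work instead with obstructions of higher order. Suppose that $R$ is flat over $R_0=k[x_1,\dots,x_m]/(x_1^3,\dots,x_m^3)$. A quasi-deformation of $R$ moves the $m$ equations of $R_0$ in a linear space of directions $\Lambda$, spanned by linear forms in the cohomology operators $\chi_1,\dots,\chi_m$ of $R_0$. We prove that the permissible directions can be prescribed at will.

\begin{introthm}\label{intro:cone}
Let $Z\subseteq\mathbb A^m_k$ be defined by forms of positive degree. There is a flat local $R_0$-algebra $R$, the localization of a standard graded algebra, such that for each finitely generated $R_0$-module $M$ the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\cidim_R(R\otimes_{R_0}M)$ is finite;
\item over some extension field $k'$ of $k$ there is a linear subspace $\Lambda$ contained in $Z$ such that $\Ext_{R_0}(M,k)\otimes_kk'$ is finitely generated over $\Sym(\Lambda)$.
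\end{enumerate}
If $Z$ is defined by quadrics, then there is also an artinian Gorenstein flat local $R_0$-algebra with this property.
\end{introthm}

The first assertion combines Proposition~\ref{p:classification} and Theorem~\ref{t:graded}, and the second uses Theorem~\ref{t:gorenstein}. Theorem~\ref{intro:sum} is the case of two crossing lines, and Theorem~\ref{intro:vpd} comes from a weighted version of the construction applied to a cusp. A double point gives a standard graded counterexample to Avramov's embedded deformation problem; see Section~\ref{sec:embedded}, where earlier work on that problem is discussed.

The mechanism is as follows. Equations of degree at most three limit how much order an element can lose when it is divided by the parameter of a deformation, and flatness carries this bound to every extension of $R$. We then arrange that an equation of $Z$ is a consequence, of high degree, of quadratic relations. A deformation that leaves $Z$ would make a minimal generator of the maximal ideal lie in its square.

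Several ingredients have a history. Failure of lifting along a regular element was discovered by Hochster \cite{Hoc}, and trivial extensions are the standard means of turning such behavior of modules into behavior of rings. Our modules are transposes, in the sense of \cite{AB}, of linearly presented modules; duals of linear resolutions were used by Ullery \cite{Ull} to hide syzygies of high degree behind equations of low degree. Theorem~\ref{intro:cone} is in the spirit of Vakil's Murphy's law \cite{Vak}, and the truncation argument in Section~\ref{sec:gorenstein} is of the kind used for Hilbert schemes of points by Erman \cite{Erm} and Jelisiejew \cite{Jel}.

\section{Quasi-deformations}\label{sec:quasi}

In this section we fix notation and prove the estimate on which the paper rests. Throughout, $k$ is a field of characteristic $p\geqslant0$, and local rings are commutative and noetherian. When a standard graded $k$-algebra is treated as a local ring, we mean its localization at the irrelevant ideal.

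\begin{chunk}\label{c:operators}
A \emph{deformation} of a local ring $R'$ is a surjective local homomorphism $Q\to R'$ whose kernel is generated by a $Q$-regular sequence $t_1,\dots,t_c$. It is \emph{embedded} if the $t_j$ lie in $\fm_Q^2$. Write $k'$ for the residue field of $Q$.

Let $M$ be a finitely generated $R'$-module. Lift the differential of its minimal free resolution to $Q$, and write the square of the lift as $\sum_jt_j\tau_j$. The maps $\tau_j$ induce commuting operators of degree two on $\Ext_{R'}(M,k')$; see \cite{Eis}. We use the following theorem of Gulliksen \cite{Gul} and Avramov \cite{Avr89a}, see also \cite[Section~4]{AGP}: \emph{$\pd_QM$ is finite if and only if $\Ext_{R'}(M,k')$ is finitely generated over the polynomial ring on these operators.}
\end{chunk}

\begin{chunk}\label{c:lifts}
Let $R$ be a local $k$-algebra and $R\to R'\leftarrow Q$ a quasi-deformation. Replacing $Q$ by the completion of $Q[u]_{\fm_Q[u]}$, and $R'$ accordingly, does not affect finiteness of projective dimension over $Q$, or regularity of the closed fiber of $R\to R'$. We therefore always assume that $Q$ is complete and that $k'$ is infinite.

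The ring $Q$ need not contain a field. Set $V=k$ if $p=0$, and let $V$ be a Cohen ring of $k$ otherwise, so that $V/(p)=k$. By formal smoothness the map $V\to k\to R'$ lifts to $Q$; see \cite[Sections~28 and 29]{Mat}. Given a homomorphism $k[X]\to R$ sending a finite set of variables $X$ into $\fm_R$, we lift the images of the variables and obtain a homomorphism
\[
V[X]\longrightarrow Q\,.
\]
A form over $k$ will be identified with a chosen lift to $V[X]$ involving the same monomials, and with the image of that lift in $Q$. Note that $p$ lies in $(t_1,\dots,t_c)$.
\end{chunk}

\begin{lemma}\label{l:division}
Let $R=k[X]/(h_1,\dots,h_r)$, where $h_j$ is a form of degree $d_j$, and let $R\to Q/(t)\leftarrow Q$ be a quasi-deformation. Set $\fn=(X)Q$ and write $h_j=t\alpha_j$ in $Q$. If $a\in Q$ satisfies $ta\in\fn^n$, then
\[
a\in\fn^n+\sum_j\alpha_j\fn^{n-d_j}\,,
\]
where $\fn^i=Q$ for $i\leqslant0$. In particular, if all $d_j\leqslant3$ then $a\in\fn^{n-3}$.
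\end{lemma}

\begin{proof}
Write $ta=\sum_\mu a_\mu\mu$, where $\mu$ runs over the monomials of degree $n$ and $a_\mu\in Q$. Modulo $t$, the family $(a_\mu)$ is a syzygy on these monomials. Since $Q/(t)$ is flat over $R$, it is a linear combination of homogeneous syzygies defined over $R$. Lift the latter to homogeneous families $(s_{i\mu})_\mu$ in $V[X]$. There are then elements $b_i$ and $a'_\mu$ of $Q$ with $a_\mu=\sum_ib_is_{i\mu}+ta'_\mu$, and so
\[
ta=\sum_ib_i\Big(\sum_\mu s_{i\mu}\mu\Big)+t\sum_\mu a'_\mu\mu\,.
\]
Each $\sum_\mu s_{i\mu}\mu$ is a form of degree at least $n$ in the ideal $(p,h_1,\dots,h_r)$ of $V[X]$. Its image in $Q$ therefore lies in $t(\fn^n+\sum_j\alpha_j\fn^{n-d_j})$. It remains to cancel $t$.
\end{proof}

\subsection{Deformation cones}
Let $x=x_1,\dots,x_m$ and set $R_0=k[x]/(x_1^3,\dots,x_m^3)$. We identify $k^m$ with the span of the operators $\chi_1,\dots,\chi_m$ defined by these cubes.

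\begin{chunk}\label{c:directions}
Let $R$ be a local $R_0$-algebra and $R\to R'\leftarrow Q$ a quasi-deformation. In $Q$ we can write $x_i^3=\sum_j\lambda_{ij}t_j$. Let
\[
\Lambda(Q)\subseteq (k')^m
\]
be the span of the columns of the matrix $(\lambda_{ij})$ modulo $\fm_Q$.

Any nonzero vector of $\Lambda(Q)$ can be made the first column by an invertible linear change of $t_1,\dots,t_c$. Passing to $Q/(t_2,\dots,t_c)$, we see that this vector is the residue of $(\lambda_1,\dots,\lambda_m)$ for a quasi-deformation $R\to Q/(t)\leftarrow Q$ in which
\begin{equation}\label{eq:direction}
x_i^3=\lambda_it\quad\text{for }1\leqslant i\leqslant m\,.
\end{equation}
\end{chunk}

\begin{definition}\label{d:cone}
Let $Z\subseteq\mathbb A^m_k$ be defined by nonzero forms $\rho_1,\dots,\rho_r$ of positive degree, and let $\fq$ be the ideal of $k[x]$ generated by the forms $q_l=\rho_l(x_1^3,\dots,x_m^3)$. A local $R_0$-algebra $R$ with residue field $k$ has \emph{deformation cone $Z$} if
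\begin{enumerate}[\rm(a)]
\item $R$ is a localization of $B\otimes_{k[x]}R_0$ for a flat, finitely generated $k[x]/\fq$-algebra $B$, and
\item every quasi-deformation $R\to R'\leftarrow Q$ satisfies $\Lambda(Q)\subseteq Z$.
\end{enumerate}
\end{definition}

Condition (a) implies that $R$ is flat over $R_0$. Since $k'$ is infinite, condition (b) may be checked one vector at a time: it says that $\rho_l(\lambda_1,\dots,\lambda_m)$ is never a unit in the situation of \eqref{eq:direction}.

\begin{proposition}\label{p:classification}
If $R$ has deformation cone $Z$, then conditions {\rm(i)} and {\rm(ii)} of Theorem~\ref{intro:cone} are equivalent for every finitely generated $R_0$-module $M$.
\end{proposition}

\begin{proof}
Let $R\to R'\leftarrow Q$ be a quasi-deformation. Lift the differential of the minimal $R_0$-free resolution of $M$ to matrices $\partial$ with entries in $(x)V[x]$. Then $\partial^2=\sum_ix_i^3\tau_i+p\tau_0$, where $\tau_0$ has entries in $(x)$. By flatness, $\partial$ reduces over $R'$ to the minimal resolution of $R'\otimes_{R_0}M$. It follows that the operator attached to $t_j$ acts on
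\[
\Ext_{R'}(R'\otimes_{R_0}M,k')=\Ext_{R_0}(M,k)\otimes_kk'
\]
as $\sum_i\lambda_{ij}\chi_i$. By \ref{c:operators}, $\pd_Q(R'\otimes_{R_0}M)$ is finite if and only if this module is finitely generated over $\Sym(\Lambda(Q))$. Thus (i) implies (ii), by condition (b).

For the converse it suffices to realize a given linear subspace $\Lambda\subseteq Z$, defined over an infinite field $k'$, as some $\Lambda(Q)$. Choose a basis $t_1,\dots,t_m$ of the $k'$-span of the $x_i^3$ such that $t_{c+1},\dots,t_m$ correspond to a basis of the linear forms vanishing on $\Lambda$. As $\Lambda\subseteq Z$, the ring $Q_0=k'[x]/(t_{c+1},\dots,t_m)$ is a $k[x]/\fq$-algebra. Hence $B\otimes_{k[x]}Q_0$ is flat over $Q_0$, and $t_1,\dots,t_c$ is regular on it. The quotient is $B\otimes_{k[x]}R_0\otimes_kk'$. Localizing at the point given by $R$ yields the desired quasi-deformation.
\end{proof}

\section{Algebras with prescribed deformations}\label{sec:graded}

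We now construct graded algebras with a given deformation cone. Set
\[
P=k[x_1,\dots,x_m,y_1,\dots,y_5]\,,\qquad\fp=(x,y)\,,\qquad N=m+5\,.
\]
The first step is to exhibit a form of arbitrary degree as the annihilator of a generator of a linearly presented module.

\begin{construction}\label{con:module}
Let $q\in k[x]$ be a nonzero form of degree $d\geqslant2$. Let
\[
0\to G_{N-1}\to\cdots\to G_1\xrightarrow{\ \partial\ }G_0\xrightarrow{\ \varepsilon\ }\fp^{d-1}\to0
\]
be the minimal multigraded free resolution over $P$. The map $\partial$ has linear entries, and $G_0$ has a basis $e_\mu$ indexed by the monomials $\mu$ of degree $d-1$. Write $q=\sum_\mu c_\mu\mu$, with linear forms $c_\mu\in k[x]$ that vanish unless $\mu\in k[x]$. With $(-)^*=\Hom_P(-,P)$, let $c^*\colon G_0^*\to P$ be evaluation at $\sum_\mu c_\mu e_\mu$, and set
\[
L_q=\coker\big(G_0^*\xrightarrow{\ (c^*,\,\partial^*)\ }P\oplus G_1^*\big)\,.
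\]
Write $\ell$ for the basis element $(1,0)$ and $g_\mu$ for the image of $e_\mu^*$. The relations $g_\mu$ are linear, so $\ell$ is a minimal generator of $L_q$. Since $\varepsilon=\sum_\mu\mu e_\mu^*$ is killed by $\partial^*$, in $P\oplus G_1^*$ there is an identity
\begin{equation}\label{eq:identity}
q\ell=\sum_\mu\mu\, g_\mu\,.
\end{equation}
\end{construction}

\begin{lemma}\label{l:module}
There is an exact sequence of $P$-modules
\[
0\to P/(q)\xrightarrow{\ \ell\ }L_q\to C\to0
\]
in which $C$ is flat over $k[x]$ and satisfies $\pd_PC\leqslant2$.
\end{lemma}

\begin{proof}
As $P/\fp^{d-1}$ has finite length, the complex
\[
0\to P\xrightarrow{\ \varepsilon\ }G_0^*\xrightarrow{\ \partial^*\ }G_1^*\to\cdots\to G_{N-1}^*
\]
is a free resolution of $E=\Ext^N_P(P/\fp^{d-1},P)$. Set $C=\coker(\partial^*)$. Then $\pd_PC\leqslant2$ and $L_q/P\ell=C$. The annihilator of $\ell$ is $c^*(\ker\partial^*)=(c^*(\varepsilon))=(q)$.

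The module $C$ is an $(N-2)$nd syzygy of $E$. For a $k[x]$-module $M$ this gives
\[
\Tor_1^{k[x]}(C,M)\cong\Tor^{k[x]}_{N-1}(E,M)=0\,,
\]
because $N-1>m$. Thus $C$ is flat over $k[x]$.
\end{proof}

\begin{construction}\label{con:ring}
Let $f$ be a regular sequence of quadrics and cubics in $k[x]$. Let $q_1,\dots,q_r$ be nonzero forms in $(f)$, and set $\fq=(q_1,\dots,q_r)$. We define
\[
L=L_{q_1}\oplus\cdots\oplus L_{q_r}\,,\qquad A=P\ltimes L\,,\qquad B=A/\fq A\,,\qquad R=A/(f)\,.
\]
Let $v$ be a set of variables corresponding to the given generators of $L$; it includes the distinguished generators $\ell_1,\dots,\ell_r$. Then $A$ is the quotient of $k[x,y,v]$ by the relations $g_\mu$ of all the summands, together with all products of two variables from $v$. These are quadrics. Hence $R$ is a standard graded algebra defined by equations of degree two and three.
\end{construction}

\begin{lemma}\label{l:flat}
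The algebra $B$ is flat over $k[x]/\fq$, and $\depth_PR\geqslant3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:module}, the $P$-module $B$ has a finite filtration with factors of the form $P/\fq P$ and $C/\fq C$, and these are flat over $k[x]/\fq$. In the same way $R$ is filtered by modules $P/(f)$ and $C/(f)C$. Since $f$ is regular on $C$, these have projective dimension at most $m+2=N-3$ over $P$.
\end{proof}

\begin{chunk}\label{c:key}
Consider a quasi-deformation, with kernel $(t)$, of any local algebra over $R$. The relations $g_\mu$ lie in $tQ$, as does $p$. Lifting \eqref{eq:identity} to $Q$ therefore gives
\begin{equation}\label{eq:key}
q_l\ell_l\in t\,\fp^{\deg q_l-1}Q\,.
\end{equation}
\end{chunk}

\begin{theorem}\label{t:graded}
In the notation of Definition~\ref{d:cone}, the algebra $R$ obtained from Construction~\ref{con:ring} with $f=x_1^3,\dots,x_m^3$ has deformation cone $Z$.
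\end{theorem}

\begin{proof}
Condition (a) holds by Lemma~\ref{l:flat}. For (b), take a quasi-deformation $R\to R'\leftarrow Q$ satisfying \eqref{eq:direction}, and set $\fn=(x,y,v)Q$. Let $\rho=\rho_l$ have degree $s$, and write $\ell=\ell_l$. The element $\rho(\lambda)t^s$ is a lift of $q_l$, so cancelling $t$ in \eqref{eq:key} gives
\[
t^{s-1}\rho(\lambda)\ell\in\fn^{3s-1}\,.
\]
After $s-1$ applications of Lemma~\ref{l:division} we find $\rho(\lambda)\ell\in\fn^2$. If $\rho(\lambda)$ were a unit, then $\ell$ would lie in $\fm_R^2R'\cap R=\fm_R^2$. This is false, as $\ell$ is one of the variables.
\end{proof}

We record for later use that the quadrics defining $A$ cannot serve as parameters of a deformation.

\begin{lemma}\label{l:quadrics}
Let $R$ be as in Construction~\ref{con:ring}, and let $R\to Q/(t)\leftarrow Q$ be a quasi-deformation with regular closed fiber. Each defining quadric of $A$ lies in $t\fm_Q$.
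\end{lemma}

\begin{proof}
Set $R'=Q/(t)$, and let $z$ lift a regular system of parameters of the fiber. By the fiberwise criterion for flatness, the induced map $R[z]\to R'$ is flat, with closed fiber $k'$. Thus
\begin{equation}\label{eq:gr}
\gr_{\fm_{R'}}(R')\cong R[z]\otimes_kk'\,.
\end{equation}
In particular, the variables $v$ are linearly independent modulo $\fm_{R'}^2$.

Suppose that a product $v_iv_j$ generates $tQ$. Then $v_i$ is regular on $Q$, so its annihilator in $R'$ is the principal ideal $v_jR'$. This annihilator contains all the variables $v$, of which there are at least two, a contradiction. Hence $v_iv_j\in t\fm_Q$.

Now write $g_\mu=t\alpha$. As $g_\mu$ is bilinear in $(x,y)$ and $v$, the previous paragraph gives $v_ig_\mu\in t\fm_Q^2$. Thus $v_i\alpha\in\fm_Q^2$, and $\alpha$ is not a unit.
\end{proof}

\section{Artinian Gorenstein algebras}\label{sec:gorenstein}

In this section $Z$ is defined by quadrics, and $R$ is the graded algebra of Theorem~\ref{t:graded}. We truncate $R$ in the direction of the variables $y$ and adjoin the dual module. This introduces equations of high degree, so a substitute for Lemma~\ref{l:division} is needed.

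\begin{chunk}\label{c:weights}
We give $R$ a second grading, by \emph{weight}, in which the $x_i$ have weight $0$ and the $y_i$ have weight $1$. The forms $q_l$ have degree $6$. In Construction~\ref{con:module} the bases of $G_0$ and $G_1$ thus have weights between $0$ and $6$, and $c^*$ preserves weights. We grade $L$ so that each $\ell_l$ has weight $7$. Then all the variables $v$ and all the relations $g_\mu$ have weights between $1$ and $7$. The part of weight at least $w$ of a module $M$ is denoted $M_{(\geqslant w)}$. Note that $R$ is generated as a $k[y]$-module by finitely many elements of weight at most $7$, so $R_{(\geqslant8)}\subseteq\fp R$.
\end{chunk}

\begin{construction}\label{con:gorenstein}
For an integer $w\geqslant15$ set
\[
\fa=R_{(\geqslant w)}\,,\qquad\bar R=R/\fa\,,\qquad W=\Hom_k(\bar R,k)\,,\qquad\Gamma=\bar R\ltimes W\,.
\]
Then $\Gamma$ is an artinian Gorenstein local $k$-algebra.

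We regard these objects as bigraded modules over $\tilde P=V[x,y]$, with $V$ as in \ref{c:lifts}, and continue to write $\fp=(x,y)$. Let $F_1\to\bar R$ and $F_2\to W$ be minimal free covers over $\tilde P$, with kernels $\Omega_1$ and $\Omega_2$. The basis of $F_1$ consists of $1$ and the variables $v$. By Lemma~\ref{l:flat},
\begin{equation}\label{eq:depth}
\Ext^i_{\tilde P}(M,R)=0\quad\text{for $i\leqslant2$ and $M\in\{k,\bar R,W\}$}\,.
\end{equation}
\end{construction}

\begin{lemma}\label{l:windows}
For $w\gg0$ the $\tilde P$-module $\fa$ has generators and relations of weights in $[w,w+5]$, and $\Omega_2$ has generators and relations of weights in some interval of length~$5$.
\end{lemma}

\begin{proof}
The Koszul complex on $y$ with coefficients in $\fa$ is zero in weights less than $w$. In weights at least $w+5$ it agrees with the Koszul complex with coefficients in $R$, and this is exact in large weights because $R$ is finite over $k[y]$. The remaining generators of the ideal $(p,x,y)$ have weight zero. So for $w\gg0$ all of $\Tor^{\tilde P}(\fa,k)$ lies in weights $[w,w+5]$, which proves the first claim.

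By self-duality of the Koszul complex, $\Ext_{\tilde P}(k,\fa)$ also lies in an interval of weights of length $5$. For $i\leqslant2$, \eqref{eq:depth} gives an embedding of $\Ext^i_{\tilde P}(k,\bar R)$ in $\Ext^{i+1}_{\tilde P}(k,\fa)$. The $k$-dual of $\Ext^i_{\tilde P}(k,\bar R)$ is $\Tor_i^{\tilde P}(W,k)$, and the cases $i=1,2$ give the second claim.
\end{proof}

From now on $w$ is large enough for Lemma~\ref{l:windows} to hold.

\begin{lemma}\label{l:maps}
For $i=1,2$, each $\tilde P$-linear map $\psi\colon\Omega_i\to\bar R$ sends $\Omega_i\cap\fp^5F_i$ into $\fp\bar R$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is homogeneous, lowering weights by an integer $e$.

Let $i=2$. If all generators of $\Omega_2$ are sent to weights at least $8$, then the image of $\psi$ lies in $\fp\bar R$ by \ref{c:weights}. Otherwise, by Lemma~\ref{l:windows}, the generators and relations of $\Omega_2$ have weights at most $e+12$. Since $R\to\bar R$ is bijective in weights at most $12$, the map $\psi$ lifts to a map $\Omega_2\to R$. This extends to $F_2$ by \eqref{eq:depth}, and so it sends $\Omega_2\cap\fp^5F_2$ into $\fp^5R$.

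Let $i=1$, and let $\Omega_0$ be the kernel of $F_1\to R$. It is generated by the $g_\mu$ and by the products of basis elements with $p$ and with the $x_j^3$. These generators have weight at most $7$, and their coefficients are forms of degree at most $3$. Since $\Omega_1$ agrees with $\Omega_0$ in weights less than $w$, we have
\[
\Omega_1\cap\fp^5F_1\subseteq\fp^2\Omega_0+(F_1)_{(\geqslant w)}\,.
\]
If $e\leqslant w-8$, then $\psi$ sends both summands into $\fp\bar R$. Suppose that $e\geqslant w-7$. Then $e\geqslant8$, so $\psi$ kills $\Omega_0$ and factors through $\Omega_1/\Omega_0=\fa$. The generators and relations of $\fa$ have weights at most $w+5\leqslant e+12$. As before, $\psi$ lifts to a map $\fa\to R$, and by \eqref{eq:depth} this extends to a map $R\to R$ lowering weights by $e$. Such a map is zero, because $R$ is generated in weights at most $7$. Hence $\psi=0$.
\end{proof}

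\begin{theorem}\label{t:gorenstein}
The algebra $\Gamma$ has deformation cone $Z$.
\end{theorem}

\begin{proof}
Set $S=k[x]/\fq$. By Lemma~\ref{l:flat} each weight component of $B$ is a finite free $S$-module, and hence so is $\bar B=B/B_{(\geqslant w)}$. The $S$-algebra $\bar B\ltimes\Hom_S(\bar B,S)$ is finite and free, and its base change to $R_0$ is $\bar R\ltimes\Hom_{R_0}(\bar R,R_0)$. This is $\Gamma$, since $R_0$ is artinian Gorenstein. Thus condition (a) of Definition~\ref{d:cone} holds.

For (b), let $\Gamma\to R'\leftarrow Q$ be a quasi-deformation satisfying \eqref{eq:direction}, and suppose that $\rho_l(\lambda)$ is a unit. Write $\ell=\ell_l$. By \eqref{eq:key} there is an equation
\[
t\ell=\sum_\mu a_\mu\mu
\]
in $Q$, where $\mu$ runs over the monomials of degree $5$ in $x,y$.

Set $F=F_1\oplus F_2$ and $\Omega=\Omega_1\oplus\Omega_2$, so that $\Gamma=F/\Omega$. Lift $F\to\Gamma\to R'$ to a $\tilde P$-linear map $\sigma\colon F\to Q$. It sends $\Omega$ into $tQ$, and dividing by $t$ and reducing modulo $t$ defines a $\tilde P$-linear map $\varphi\colon\Omega\to R'$. By flatness of $R'$ over $\Gamma$, exactly as in the proof of Lemma~\ref{l:division}, we can write
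\[
a_\mu=\sum_ib_i\sigma(s_{i\mu})+ta'_\mu\quad\text{with}\quad s_{i\mu}\in F\quad\text{and}\quad\omega_i:=\sum_\mu\mu s_{i\mu}\in\Omega\cap\fp^5F\,.
\]
Substituting and cancelling $t$ shows that, in $R'$,
\[
\ell\in\sum_i\varphi(\omega_i)R'+\fp^5R'\,.
\]
Flatness also gives $\Hom_{\tilde P}(\Omega,R')=\Hom_{\tilde P}(\Omega,\Gamma)\otimes_\Gamma R'$. By Lemma~\ref{l:maps}, every map $\Omega\to\Gamma$ sends $\omega_i$ into the ideal $\fp\Gamma+W$. Therefore $\ell$ lies in $(\fp\Gamma+W)R'\cap\Gamma=\fp\Gamma+W$. This is impossible, since $\ell$ is nonzero in $\Gamma/(\fp\Gamma+W)=\bar R/\fp\bar R$.
\end{proof}

Together with Proposition~\ref{p:classification} and Theorem~\ref{t:graded}, this proves Theorem~\ref{intro:cone}.

\section{Examples of obstructed quasi-deformations}\label{sec:examples}

In this last section we apply the constructions above to unions of coordinate subspaces, to a cusp, and to a double point.

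\subsection{Direct sums}\label{sec:sums}
If $R$ is a flat local $R_0$-algebra, then each $x_i$ is an exact zero-divisor on $R$, with annihilator $(x_i^2)$.

\begin{theorem}\label{t:simplicial}
Let $\Delta$ be a simplicial complex with vertex set $\{1,\dots,m\}$. There is a local $k$-algebra $R$, with exact zero-divisors $x_1,\dots,x_m$, such that for each set of vertices $\sigma$
\[
\cidim_R\Big(\bigoplus_{i\in\sigma}R/(x_i)\Big)<\infty\quad\text{if and only if}\quad\sigma\in\Delta\,.
\]
If $\Delta$ is a flag complex, then $R$ can be chosen artinian and Gorenstein.
\end{theorem}

\begin{proof}
Let $Z$ be defined by the Stanley--Reisner ideal of $\Delta$. It is the union of the coordinate subspaces indexed by the faces, and it is defined by quadrics when $\Delta$ is flag. Choose $R$ with deformation cone $Z$, using Theorem~\ref{t:graded} or Theorem~\ref{t:gorenstein}.

The differentials in the minimal resolution of $R_0/(x_i)$ are alternately $x_i$ and $x_i^2$. So $\Ext_{R_0}(R_0/(x_i),k)$ is free of rank two over $k[\chi_i]$, and the other operators act as zero. It becomes finitely generated over $\Sym(\Lambda)$ exactly when the $i$th coordinate does not vanish on $\Lambda$. A linear subspace of $Z$ is irreducible, so it lies in one of the coordinate subspaces making up $Z$. Hence there is one on which no coordinate $i\in\sigma$ vanishes if and only if $\sigma\in\Delta$. Now apply Proposition~\ref{p:classification}.
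\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:sum}]
Parts (1) and (2) are Theorem~\ref{t:simplicial} for two isolated vertices. In this case $Z$ is the union of the two axes, and $R=B/(x_1^3,x_2^3)$ for a local ring $B$ that is flat over $k[x_1,x_2]/(x_1^3x_2^3)$.

For (3), the ring $Q=B/(x_1)$ is flat over $k[x_2]$. Thus $Q\to Q/(x_2^3)=S$ is a deformation, and $T=Q/(x_2)$ has projective dimension one over $Q$. So $\cidim_ST$ is finite, and $\cidim_RS$ is finite by (1). On the other hand $T=R\otimes_{R_0}k$, and $\Ext^n_{R_0}(k,k)$ has rank $n+1$. This module is not finitely generated over a polynomial ring in one variable, and $Z$ contains no plane. By Proposition~\ref{p:classification}, $\cidim_RT$ is infinite.
\end{proof}

\begin{remark}
Nothing in the shape of the resolutions reveals this behavior, since all of them are extended from the complete intersection $R_0$ along a flat map. In particular, the three homomorphisms in Theorem~\ref{intro:sum}(3) are quasi-complete intersection in the sense of \cite{AHS}. In characteristic zero their derived fibers are free graded-commutative algebras with zero differential, so they are Koszul homomorphisms in the sense of \cite{BCLP}.
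\end{remark}

\subsection{Virtual projective dimension}\label{sec:vpd}
The cusp $f_1^3=f_2^2$ is parametrized by $f_1=s^2$ and $f_2=s^3$, so deforming along it calls for a square root of $f_1$. A flat extension can supply this root, but only at the cost of a singular fiber. The next result makes this precise, and it proves Theorem~\ref{intro:vpd}.

\begin{theorem}\label{t:vpd}
Let $R$ be obtained from Construction~\ref{con:ring} with $m=3$, with
\[
f_1=x_1x_2\,,\qquad f_2=x_3^3\,,
\]
and with the single form $q=f_1^3-f_2^2$. The module $M=R/(x_1)$ has finite complete intersection dimension. However, $\pd_Q(R'\otimes_RM)$ is infinite for every quasi-deformation $R\to R'\leftarrow Q$ with regular closed fiber.
\end{theorem}

\begin{proof}
The forms $s^2-f_1$, $f_2-sf_1$, $f_1$ generate an ideal of height three in $k[x,s]$, so they are a regular sequence. In
\[
Q_0=k[x,s]/(s^2-f_1,\ f_2-sf_1)
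\]
we have $q=0$. By Lemma~\ref{l:flat} the ring $Q=B\otimes_{k[x]}Q_0$ is flat over $Q_0$. Hence $f_1$, and with it $x_1$, is regular on $Q$. The quotient $R'=Q/(f_1)=R[s]/(s^2)$ is flat over $R$, and $R'\otimes_RM=Q/(x_1)$ has projective dimension one over $Q$. Thus $\cidim_RM$ is finite.

Now let $R\to R'\leftarrow Q$ be any quasi-deformation with regular closed fiber, and suppose that $\pd_Q(R'\otimes_RM)$ is finite. As $R$ is flat over $k[x]/(f_1,f_2)$, the minimal resolution of $M$ has differentials alternately $x_1$ and $x_2$. By \ref{c:operators} some operator acts nontrivially, so $f_1$ is a minimal generator of the kernel of $Q\to R'$. Factoring out the other generators, we obtain a deformation $R'=Q/(t)$ with $t=f_1$. We show that no such deformation exists.

Set $\fm=\fm_Q$. As in the proof of Lemma~\ref{l:quadrics}, we have a quasi-deformation of $R[z]$, and the variables $x,y,v,z$ generate $\fm$. Write $f_2=\lambda t$. Then $q=t^2(t-\lambda^2)$, so \eqref{eq:key} gives $t(t-\lambda^2)\ell\in\fm^5$. By Lemma~\ref{l:division} we get $(t-\lambda^2)\ell\in\fm^2$, and therefore $\lambda\in\fm$. The only cubic equation of $R[z]$ is $f_2$. Hence Lemma~\ref{l:division} now shows that $ta\in\fm^n$ implies $a\in\fm^{n-2}$. In other words, the quadric $f_1$ is a nonzerodivisor on $\gr_\fm(Q)$.

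Set $A'=A[z]\otimes_kk'$, and let $\lambda_1\in A'$ be a linear form representing $\lambda$ modulo $\fm^2$. By Lemma~\ref{l:quadrics} the defining quadrics of $A$ lie in $t\fm\subseteq\fm^3$. There are thus surjective homomorphisms of graded algebras
\[
A'/(f_2-\lambda_1f_1)\longrightarrow\gr_\fm(Q)\longrightarrow\gr_{\fm_{R'}}(R')=A'/(f_1,f_2)\,,
\]
where the equality is \eqref{eq:gr}. The kernel $K$ of the first map is contained in $(f_1)$. Since $f_1$ is a nonzerodivisor on $\gr_\fm(Q)$ we get $K=f_1K$, and so $K=0$.

In $A'/(f_2-\lambda_1f_1)$ we have $0=q\ell=f_1^2(f_1-\lambda_1^2)\ell$, and $f_1$ may be cancelled. Comparing degrees, there is a scalar $\kappa\in k'$ such that
\[
(f_1-\lambda_1^2)\ell=\kappa(f_2-\lambda_1f_1)\quad\text{in }A'\,.
\]
Setting all variables other than $x_3$ to zero shows that $\kappa=0$. Let $\lambda_0\in k'[x,y,z]$ be the part of $\lambda_1$ not involving $v$. Since the variables $v$ kill $\ell$, the quadric $f_1-\lambda_0^2$ kills $\ell$. By Lemma~\ref{l:module} the annihilator of $\ell$ in $k'[x,y,z]$ is generated by the sextic $q$. Hence $x_1x_2=\lambda_0^2$ in this polynomial ring, which is absurd.
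\end{proof}

\subsection{The embedded deformation problem}\label{sec:embedded}
Let $R=k[X]/I$ with $I\subseteq(X)^2$. A nontrivial embedded deformation of $\widehat R$ gives rise to a nonzero central element of degree two in the homotopy Lie algebra $\pi^*(R)$, and Avramov \cite{Avr89b} asked about the converse. L\"ofwall \cite{Lof} proved it for Koszul algebras, and Briggs, Grifo and Pollitz \cite{BGP} for monomial rings. Dupont found a counterexample that is not standard graded; see the account in \cite{BGP}. Iyengar \cite{Iye} showed that a free summand of $I/I^2$ is enough to produce a nonzero central element of $\pi^2(R)$.

\begin{theorem}\label{t:embedded}
Let $R=k[X]/I$ be obtained from Construction~\ref{con:ring} with $m=1$, $f=x^3$ and $q=x^6$. Then $I$ is generated by quadrics and one cubic, and $I/I^2$ has a free summand of rank one. However, $\widehat R$ has no nontrivial embedded deformation.
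\end{theorem}

\begin{proof}
The ring $B$ is flat over $k[x]/(x^6)$, so its ideal $x^3B$ has square zero and is isomorphic to $B/(x^3)=R$. The surjection $k[X]\to B$ maps $I$ onto $x^3B$. It therefore induces a surjection $I/I^2\to R$, which splits.

A nontrivial embedded deformation of $\widehat R$ would give a quasi-deformation $R\to Q/(t)\leftarrow Q$ with $t\in\fm_Q^2$, whose closed fiber is a field. Then $\fm_Q=(X)Q$. By Lemma~\ref{l:division}, with $a=1$ and $n=2$, one of the defining equations of $R$ is a unit multiple of $t$. Lemma~\ref{l:quadrics} excludes the quadrics. Theorem~\ref{t:graded}, for the double point $Z\subseteq\mathbb A^1_k$, excludes $x^3$.
\end{proof}

The closed fiber used in Theorem~\ref{t:vpd} is a hypersurface, and we do not know whether worse singularities are ever required.

\begin{question}
Can finiteness of complete intersection dimension always be witnessed by a quasi-deformation whose closed fiber is complete intersection?
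\end{question}

\end{document}
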